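\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}

\title[Contracting convex hypersurfaces by powers of $\sigma_k$]{Contracting convex hypersurfaces by powers of the $\sigma_k$-curvature in Euclidean space and in the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed, strictly convex hypersurfaces of $\R^{n+1}$ and $\Sp^{n+1}$ which contract with speed $\sigma_k^\alpha$. If $n\ge 2k$, we prove that they become round for every $\alpha\in[1/k,1]$, with no symmetry or pinching assumption. The proof rests on a new entropy, obtained by gluing two curvature integrands, and on a Harnack inequality. For axially symmetric hypersurfaces we prove the same conclusion for all $1\le k\le n$ and all $\alpha\ge1/k$. These results remove, respectively, the symmetry assumption (for $2\le k\le n/2$) and the upper bound on $\alpha$ from the theorems of Li, Wang and Wu.
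\end{abstract}

\maketitle

\section{Introduction}
Let $n\ge2$, and write $\R^{n+1}(0)=\R^{n+1}$ and $\R^{n+1}(1)=\Sp^{n+1}$. Given a smooth, closed, strictly convex hypersurface $X_0:M\to\R^{n+1}(\epsilon)$, the $\sigma_k^\alpha$-curvature flow is the solution $X:M\times[0,T)\to\R^{n+1}(\epsilon)$ of
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=-\sigma_k^\alpha\,\nu,\qquad X(\cdot,0)=X_0 .
\end{equation}
Here $\nu$ is the outer unit normal and $\sigma_k$ is the $k$-th elementary symmetric function of the principal curvatures $\lambda_1,\dots,\lambda_n$. For $\alpha\ge1/k$ the hypersurfaces $M_t=X(M,t)$ stay smooth and strictly convex and shrink to a point $x_*$ at a finite time $T$, by \cite{AMZ} for $\epsilon=0$ and \cite{LL} for $\epsilon=1$.

Let $\Theta(t)$ be the radius of the spherical solution which disappears at time $T$, and write $M_t$ as a radial graph in geodesic polar coordinates about $x_*$. We say that $M_t$ \emph{contracts to a round point} if the graph function divided by $\Theta$ tends to $1$ in $C^\infty(\Sp^n)$, exponentially in the time $-\log\Theta$.

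\subsection{Background}
For $\alpha=1/k$, contraction to a round point is due to Huisken \cite{Hu}, Chow \cite{Ch} and Andrews \cite{A07} in $\R^{n+1}$, and to Gerhardt \cite{Ge} in $\Sp^{n+1}$. For $k=n$ and $\alpha>\frac1{n+2}$, the limit shape is round by the work of Andrews, Guan and Ni \cite{AGN} and Brendle, Choi and Daskalopoulos \cite{BCD}. Chen and Huang \cite{CH} extended this to space forms.

For $k<n$ and $\alpha>1/k$, convergence was first obtained for sufficiently pinched initial data \cite{Sch,AS,AM,LL}. Pinching is not needed for surfaces moving by $H^\alpha$ with $\alpha\le5$ \cite{Sch,HLWZ}. Gao, Li and Ma \cite{GLM} proved that closed, strictly convex self-similar solutions in $\R^{n+1}$ are spheres.

Li, Wang and Wu \cite{LWW} treated axially symmetric hypersurfaces in both spaces, for $n\ge3$ and $1/k\le\alpha\le c_\epsilon(n,k)$. Their constants satisfy $c_\epsilon(n,k)\le\frac1{k-1}$ when $k\ge2$. They also asked whether convergence holds without symmetry for some $\alpha>1/k$. Risa and Sinestrari \cite{RS} allowed all powers for those axially symmetric hypersurfaces of $\R^{n+1}$ whose axial curvature is everywhere the smallest. Recently Luo, Wei, Zhang and Zhou \cite{LWZZ} found a monotone entropy for $\alpha=1$ and $2\le k\le n-1$, and settled this case in $\R^{n+1}$ without symmetry.

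\subsection{The main theorems}
Our first theorem needs no symmetry, and covers the whole interval between the exponents of \cite{A07} and \cite{LWZZ}.

\begin{thm}\label{thm1}
Let $\epsilon\in\{0,1\}$, $2\le k\le n/2$ and $1/k\le\alpha\le1$. Then every smooth, closed, strictly convex hypersurface of $\R^{n+1}(\epsilon)$ contracts to a round point under \eqref{flow}.
\end{thm}

For these $k$ the interval $[1/k,1]$ contains the one in \cite{LWW}. Our second theorem keeps the symmetry and has no upper bound on $\alpha$.

\begin{thm}\label{thm2}
Let $\epsilon\in\{0,1\}$, $1\le k\le n$ and $\alpha\ge1/k$. Then every smooth, closed, strictly convex, axially symmetric hypersurface of $\R^{n+1}(\epsilon)$ contracts to a round point under \eqref{flow}.
\end{thm}

\begin{rem}
(i) For $\epsilon=0$ and $k<n$ the bound $\alpha\ge1/k$ cannot be lowered. Silva Neto \cite{SN} constructed non-round, strictly convex, axially symmetric self-similar solutions for $\frac n{n+2}<k\alpha<1$.

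(ii) One expects Theorem \ref{thm2} to hold without symmetry. We do not prove this. Our entropy argument uses both $\alpha\le1$ and $n\ge2k$.

(iii) Since the case $\alpha=1/k$ is known, we assume $\alpha>1/k$ from now on.
\end{rem}

\subsection{Outline of the proof and organization of the paper}
In \S\ref{sec2} we fix notation and collect the evolution equations.

In \S\ref{sec3} we prove an integral bound for the gradient of the speed $F$. From \cite{LWZZ} we take the idea of integrating a power of $F$ times a mean of the principal radii, and the idea of deducing $C^0$ convergence from the dissipation. For $\alpha<1$ the derivative of such an integral contains an additional term, a negative multiple of $\partial_t\log F$.

We treat this term in two ways. Where the principal radii are not too spread out, we use the mean $\sigma_{n-k}^{1/(n-k)}$ and integrate by parts. Elsewhere we use the largest radius, as in the maximum principle of \cite{BCD}, and discard the term by a Harnack inequality. When $n\ge2k$ the two regions overlap enough for the integrands to be glued. The error terms caused by the curvature of $\Sp^{n+1}$ are integrable in time.

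In \S\ref{sec4} we give a criterion for convergence and prove both theorems. Theorem \ref{thm2} does not use the entropy. It follows from a one-sided pinching estimate, a barrier, a reflection argument and a count of sign changes.

\section{Notations and preliminaries}\label{sec2}
Let $E_j=\sigma_j/\binom nj$. After a constant change of time scale, the speed is $F=E_k(\lambda)^\alpha$. We put
\[
\beta=k\alpha>1,\qquad d=n-k,\qquad \rho(t)=\big((1+\beta)(T-t)\big)^{\frac1{1+\beta}} .
\]
The inner and outer radii of $M_t$ are denoted by $\rho_-$ and $\rho_+$. Comparison with spheres gives $\rho_-\le\Theta\le\rho_+$, and $\Theta=\rho(1+O(\rho^2))$. Positive constants $c,C$, and those implicit in $O(\cdot)$, may depend on $n,k,\alpha$ and $M_0$, but not on $t$.

\subsection{Properties of the elementary symmetric functions}
Let $x_1,\dots,x_N>0$. Choose a $j$-element subset $S$ of $\{1,\dots,N\}$ with probability $\prod_{i\in S}x_i/\sigma_j(x)$. The probability that $i\in S$ is
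\[
\pi_i^j(x)=\frac{x_i\sigma_{j-1}(x|i)}{x_i\sigma_{j-1}(x|i)+\sigma_j(x|i)},
\]
where $x|i$ is $x$ with $x_i$ omitted. These numbers are ordered in the same way as the $x_i$, and
\begin{equation}\label{incl}
\sum_i\pi_i^j=j,\qquad \pi_i^{j-1}\le\pi_i^j .
\end{equation}
The inequality holds because $\sigma_{j-1}/\sigma_j$ increases with $j$, by Newton's inequalities.

Let $r$ be the inverse of the Weingarten map, with eigenvalues $r_i=1/\lambda_i$ and $r_1\ge\dots\ge r_n$. We regard $F=(E_d(r)/\det r)^\alpha$ as a function of $r$, and dots denote derivatives with respect to $r$. From now on $S$ is the random $k$-element subset associated with $\lambda$, and $p_i=\PP(i\in S)$. Thus $p_1=\min_ip_i\le k/n$.

Set $a=-\dot F$ and $b=F\dot\sigma_d/\sigma_d$. In a frame which diagonalizes $r$, both tensors are diagonal and
\begin{equation}\label{ab}
a^{ii}=\frac{\alpha Fp_i}{r_i},\qquad b^{ii}=\frac{F(1-p_i)}{r_i}.
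\end{equation}
The Newton--Maclaurin inequalities give $\tr a\ge\beta F^{1+1/\beta}$ and, for $k<n$,
\begin{equation}\label{trb}
\tr b=dF\frac{E_{d-1}(r)}{E_d(r)}\ge\frac{dF}{E_d(r)^{1/d}}\ge\frac{dF}{E_1(r)} .
\end{equation}

\begin{lem}\label{hess}
Let $V_{ij}=\sqrt{r_ir_j}\,y_{ij}$ be symmetric, let $Y=\sum_{i\in S}y_{ii}$, and let $\bar Y$ be the expectation of $Y$. Then $\dot F(V)=-\alpha F\bar Y$ and
\begin{align*}
(\log\sigma_d)^{\cdot\cdot}(V,V)&=\Var Y-\sum_{i,j}\PP(i,j\notin S)\,y_{ij}^2,\\
\ddot F(V,V)&=\alpha F\Big(\alpha\bar Y^2+\Var Y+\sum_{i,j}\PP(i\in S\text{ or }j\in S)\,y_{ij}^2\Big).
\end{align*}
In particular $F$ is a convex function of $r$.
\end{lem}

\begin{proof}
The quotient $\sigma_d(r+eV)/\sigma_d(r)$ is the expectation of the principal minor of $I+ey$ indexed by the complement of $S$. Also $\det(r+eV)/\det r=\det(I+ey)$. Expand the logarithms to second order in $e$.
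\end{proof}

We shall also use the Codazzi inequality of \cite[Proposition 3.1]{LWZZ}. If $k<n$, $V_{ijm}$ is totally symmetric and $v_m=\sum_iV_{iim}$, then
\begin{equation}\label{codazzi}
\sum_m\ddot F(V_{\cdot\cdot m},V_{\cdot\cdot m})\ge\frac{2\,a(v,v)}{\tr r}+\frac1F\sum_m\dot F(V_{\cdot\cdot m})^2 .
\end{equation}
It is stated there for $\alpha=1$, and the chain rule gives it for all $\alpha>0$.

\subsection{Evolution equations}
We use the Gauss map parametrization and its spherical analogue (see \cite{A94,Ge,BIS}). Let $\hat g=\langle d\nu,d\nu\rangle$, with connection $\nabla$ and volume element $d\hat\mu$. All norms and traces refer to $\hat g$. The tensor $\nabla r$ is totally symmetric, so the tensors $\dot\sigma_j(r)$ are divergence free. The sectional curvatures of $\hat g$ in the principal planes are $1+\epsilon r_ir_j$.

Reparametrize the flow so that $\partial_tX=-F\nu-d\nu(\nabla F)$. Then $\partial_t\nu=\epsilon FX$, and differentiating $dX=d\nu\circ r$ gives
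\begin{equation}\label{evol}
\partial_t\hat g=2\epsilon Fr,\qquad \partial_tr=-\nabla^2F-F(I+\epsilon r^2).
\end{equation}
In the second formula $r$ is an endomorphism. Let $\LL=a^{ij}\nabla_i\nabla_j$. From \eqref{evol} and the Ricci identity,
\begin{align}
(\partial_t-\LL)F&=\big(\tr a+\epsilon\tr(ar^2)\big)F,\label{evF}\\
(\partial_t-\LL)r^m_m&=-\ddot F(\nabla_mr,\nabla_mr)-r_m\tr a+(\beta-1)F\label{evr}\\
&\quad+\epsilon\big(r_m\tr(ar^2)-(1+\beta)Fr_m^2\big).\notag
\end{align}
Since $\tr(ar)=\beta F$, the right-hand side of \eqref{evr} is negative for $m=1$. Hence $r_1\le C$ on $[0,T)$.

For a point $o$ let $u_o=\langle X-o,\nu\rangle$. Put $\gamma_o=1$ if $\epsilon=0$, and $\gamma_o=\langle X,o\rangle$ if $\epsilon=1$. Then $\nabla^2u_o=\gamma_or-u_oI$ and
\begin{equation}\label{evu}
\partial_tu_o=-\gamma_oF,\qquad(\partial_t-\LL)u_o=u_o\tr a-(1+\beta)\gamma_oF .
\end{equation}

Finally, set
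\[
\ell=\nabla\log F,\qquad Q=\partial_t\log F,\qquad\Box=\partial_t-\LL-2a(\ell,\nabla\,\cdot\,).
\]
Let $G(r)$ be smooth, symmetric, positive, increasing and homogeneous of degree one. Then \eqref{evF}, \eqref{evr} and $r_1\le C$ give
\begin{equation}\label{evP}
\Box\log(FG)=(\beta-1)F\,\frac{\tr\dot G}{G}-D_G+O(F),
\end{equation}
where
\[
D_G=a(\ell,\ell+2\nabla\log G)+\sum_m\Big(\frac{\dot G^{mm}}G\ddot F+a^{mm}(\log G)^{\cdot\cdot}\Big)(\nabla_mr,\nabla_mr).
\]
For $G=E_1$ and $k<n$, inequality \eqref{codazzi} yields
\begin{equation}\label{Dtrace}
D_{E_1}\ge\frac{|\nabla F|^2}{F\tr r}.
\end{equation}

\subsection{Central projection}\label{proj}
Let $t$ be close to $T$, and let $o$ be a point close to $x_*$. If $\epsilon=1$, we project the hemisphere about $o$ from the center of the sphere onto the tangent space at $o$. If $\epsilon=0$, we take $o$ as the origin. The image of $M_t$ bounds a convex body $K_t$, with support function $h(\cdot,t)$ on $\Sp^n$. Unless stated otherwise, $o=x_*$.

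Let $\bar\nabla$ be the round connection, and put
\[
|x|^2=h^2+|\bar\nabla h|^2,\qquad J=\Big(I+\frac{\epsilon\,\bar\nabla h\otimes\bar\nabla h}{1+\epsilon h^2}\Big)^{-1/2}.
\]
For $\epsilon=1$ we have $X=(x,1)/\sqrt{1+|x|^2}$ and $\nu=(z,-h)/\sqrt{1+h^2}$, where $x=hz+\bar\nabla h$. It follows that $\hat g=(1+\epsilon h^2)^{-1}J^{-2}$ and
\begin{equation}\label{evh}
\partial_th=-\sqrt{(1+\epsilon h^2)(1+\epsilon|x|^2)}\,F,\qquad r\sim\sqrt{\frac{1+\epsilon h^2}{1+\epsilon|x|^2}}\,J(\bar\nabla^2h+hI)J,
\end{equation}
where $\sim$ denotes conjugacy. So $\hat g$, the principal radii and the speed agree with the round metric, the principal radii of $\partial K_t$ and $-\partial_th$, up to factors $1+O(|x|^2)$. By Lemma \ref{hess}, the equation for $h$ is parabolic and concave in $\bar\nabla^2h$.

\section{The entropy estimate}\label{sec3}
\subsection{A key estimate}
Throughout this section $2\le k\le n/2$ and $1/k<\alpha\le1$.

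\begin{thm}\label{key}
Along the flow,
\[
\int_0^T\!\!\int_MF^{\frac1\beta-1}|\nabla F|^2\,d\hat\mu\,dt<\infty .
\]
\end{thm}

To define the entropy, put
\[
\eta=\frac1\alpha-1=\frac{k-\beta}\beta,\qquad q=\frac{n-\beta}{\beta-1}>1,\qquad s=\frac{k-\beta}{n-\beta}\in\Big[0,\frac12\Big),
\]
so that $1-s=d/(n-\beta)$. Let
\[
P_0=FE_d(r)^{1/d},\qquad P_1=Fr_1,\qquad w=q\log\frac{(1-s)P_1}{P_0}.
\]
Let $\psi(w)$ be $0$ for $w\le0$, $w^2/2$ for $0\le w\le1$, and $w-\frac12$ for $w\ge1$. For $\alpha<1$ the entropy is
\begin{equation}\label{entropy}
\mathcal E=\int_Me^Z\,d\omega,\qquad Z=q\log P_0+\psi(w),
\end{equation}
where
\[
d\omega=F\det r\,d\hat\mu=F^{-\eta}E_d(r)\,d\hat\mu .
\]
Thus $e^Z=P_0^q$ where $w\le0$, and $e^Z$ is a constant multiple of $P_1^q$ where $w\ge1$.

\subsection{A Harnack inequality}
The next lemma replaces Andrews' Harnack inequality \cite{A94}, and holds in both spaces.

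\begin{lem}\label{harnack}
Let $\FF(t)=\max_{M\times[0,t]}F$. Then $Q\ge-C\FF(t)$ and $\int_0^T\FF\,dt<\infty$.
\end{lem}

\begin{proof}
By \eqref{evol}, the Christoffel symbols of $\hat g$ satisfy
\[
\partial_t\Gamma_{ij}^m=\epsilon\,(F_ir_{jm}+F_jr_{im}-F_mr_{ij}+F\nabla_mr_{ij}).
\]
Differentiating $\partial_tF=-\tr(a\,\partial_tr)$ in time and using \eqref{evF}, we get
\[
\Box Q=\frac{\ddot F(\partial_tr,\partial_tr)}F+2\epsilon\tr\big(ar(\partial_tr-\nabla^2F)\big)+\epsilon\sum_i(1+\beta-2\alpha p_i)F_i^2 .
\]
The last sum is nonnegative, and $-\nabla^2F\ge\partial_tr$. With $y_i=(\partial_tr)_{ii}/r_i$, Lemma \ref{hess} gives
\[
\Box Q\ge Q^2+\alpha\sum_ip_i\big(y_i^2+4\epsilon Fr_iy_i\big)\ge Q^2-CF^2 .
\]
The maximum principle proves the first claim.

For the second claim we may assume that $\FF$ is unbounded. For large $j$ let $t_j$ be the first time at which $\FF=2^j$, and let $F(z_j,t_j)=2^j$. On $[t_j,t_{j+1}]$ the first claim gives
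\[
F(z_j,t)\ge2^j\exp\big(-C2^j(t-t_j)\big).
\]
Near $T$ we have $0<u_{x_*}\le2\rho_+$ and $\partial_tu_{x_*}\le-F/2$. Integration in time yields
\[
\min\{1,2^j(t_{j+1}-t_j)\}\le C\rho_+(t_j).
\]
Since $\rho_+\to0$, we obtain $2^j(t_{j+1}-t_j)\le C\rho_+(t_j)$ for large $j$. In particular $T-t_j\le C2^{-j}$.

As $r_1\le C$, the body $K_t$ is an intersection of balls of a fixed radius. It therefore contains a ball of radius $c\rho_+^2$ about the midpoint of a diameter. So $\rho_+^2\le C\rho_-\le C\rho$, and $\rho_+(t_j)$ decays geometrically. Hence $\sum_j2^j(t_{j+1}-t_j)<\infty$.
\end{proof}

\subsection{The gradient terms and the overlap}
Write $\nabla_mr_{ij}=\sqrt{r_ir_jr_m}\,y_{ijm}$. The tensor $y$ is totally symmetric. Let $Y_m=\sum_{i\in S}y_{iim}$, so that $\ell_m=-\alpha\sqrt{r_m}\,\bar Y_m$.

\begin{lem}\label{lemP0}
We have $\Box\log P_0=\frac{\beta-1}d\tr b-D+O(F)$ with $D\ge0$.
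\end{lem}

\begin{proof}
This is \eqref{evP} with $G=E_d^{1/d}$ and $D=D_G$. Put $\Lambda_m=\sum_iy_{iim}$. By Lemma \ref{hess},
\begin{align*}
\frac{d\,D}{\alpha F}={}&\sum_m\Big(p_m\big(d\alpha^2\bar Y_m^2-2\alpha\bar Y_m(\Lambda_m-\bar Y_m)\big)+(1-p_m)\alpha\bar Y_m^2+\Var Y_m\Big)\\
&+\sum_{i,j,m}\big(\PP(m\notin S)-\PP(i,j\notin S)\big)y_{ijm}^2 .
\end{align*}
By the symmetry of $y$, the second line equals
\[
\sum_{i,j,m}\PP(i\in S,\ j\notin S)\,y_{ijm}^2\ \ge\ \sum_m\sum_j\PP(m\in S,\ j\notin S)\,y_{jjm}^2 .
\]

Fix $m$ and drop it from the notation. Let $Y'$ be the expectation of $Y$ given $m\in S$, and let $\bar Y-e$ be its expectation given $m\notin S$. Then $p(Y'-\bar Y)=(1-p)e$ and $\Var Y\ge(1-p)e^2$. The complement of $S$ has $d$ elements, so the Cauchy--Schwarz inequality gives
\[
\sum_j\PP(m\in S,\ j\notin S)\,y_{jjm}^2\ge\frac pd(\Lambda-Y')^2 .
\]
The terms with index $m$ therefore add up to at least
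\[
\frac pd(\Lambda-Y'-d\alpha\bar Y)^2+(1-p)\big(\alpha(\bar Y-e)^2+(1-\alpha)e^2\big)\ge0 .\qedhere
\]
\end{proof}

The function $\log P_1$ is locally Lipschitz and semiconvex in space-time. It is therefore twice differentiable almost everywhere.

\begin{lem}\label{lemP1}
Almost everywhere, $\Box\log P_1\le(\beta-1)F/r_1+CF$.
\end{lem}

\begin{proof}
At a point of twice differentiability, extend a unit eigenvector $e_1$ for $r_1$ by radial parallel transport in space, and as a unit vector in time. Then $r_{11}=r(e_1,e_1)$ touches $r_1$ from below, and \eqref{evP} holds at the point with $G=r_{11}$. It suffices to show that $D_G\ge0$. By Lemma \ref{hess},
\begin{align*}
\frac{D_G}{\alpha F}={}&\sum_mp_m\big(\alpha^2\bar Y_m^2-2\alpha\bar Y_my_{11m}-y_{11m}^2\big)+\alpha\bar Y_1^2+\Var Y_1\\
&+\sum_{i,j}\PP(i\in S\text{ or }j\in S)\,y_{ij1}^2 .
\end{align*}
For $m>1$ the pairs $(1,m)$ and $(m,1)$ in the last sum contribute at least $2p_my_{11m}^2$. This completes the $m$-th term of the first sum to a square. With $p=p_1$ we are left with
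\[
\frac{D_G}{\alpha F}\ge\alpha(1+p\alpha)\bar Y_1^2-2p\alpha\bar Y_1y_{111}+\Var Y_1+\sum_{i>1}p_iy_{ii1}^2 .
\]

For $i>1$ let $\delta_i=\PP(i\in S\mid1\notin S)-\PP(i\in S\mid1\in S)$. By \eqref{incl}, applied to $\lambda|1$, the $\delta_i$ are nonnegative and have sum $1$. Also $p_i\ge(1-p)\delta_i$. Put $e=\sum_{i>1}\delta_iy_{ii1}$. The expectations of $Y_1$ given $1\in S$ and given $1\notin S$ differ by $y_{111}-e$. Hence
\[
\Var Y_1+\sum_{i>1}p_iy_{ii1}^2\ge p(1-p)(y_{111}-e)^2+(1-p)e^2\ge\frac{p(1-p)}{1+p}\,y_{111}^2 .
\]
The resulting quadratic form in $(\bar Y_1,y_{111})$ is nonnegative if $2\alpha p^2\le1-p$. This holds because $\alpha\le1$ and $p\le k/n\le1/2$.
\end{proof}

The next lemma says that $a$ controls $b$ until the gluing is complete.

\begin{lem}\label{overlap}
Let $\alpha<1$. At every point where $w<1$ we have $a\ge\frac{\beta s}{2d}\,b$.
\end{lem}

\begin{proof}
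Let $x=(r_2,\dots,r_n)/r_1\in(0,1]^{n-1}$ and $m_j=j\sigma_j(x)/\sigma_{j-1}(x)$. By \eqref{ab},
\[
\frac{a^{ii}}{b^{ii}}\ge\frac{\alpha p_1}{1-p_1}=\frac{\alpha m_d}d .
\]
So it suffices to show that $m_d\le ks/2$ implies $w\ge1$.

We have $m_{j+1}=\sum_ix_i(1-\pi_i^j(x))$. Thus \eqref{incl} and $x_i\le1$ give $m_j\le m_{j+1}+1$. It follows that
\[
\frac{\sigma_d(r)}{r_1^d}=\sigma_d(x)+\sigma_{d-1}(x)=\Big(1+\frac{m_d}d\Big)\prod_{j=1}^{d-1}\frac{m_j}j\le\frac1{d!}\prod_{i=1}^d(m_d+i).
\]
Assume $m_d\le ks/2$. Since $\binom nd=\frac1{d!}\prod_{i=1}^d(k+i)$ and $d\ge k$, we obtain
\[
d\log\frac{P_1}{P_0}\ge\Phi\Big(\frac s2\Big),\qquad\Phi(e)=\sum_{i=1}^k\log\frac{k+i}{ke+i}.
\]
The trapezoid rule for the convex function $\log\frac{1+y}{1/4+y}$ on $[0,1]$ gives
\[
\Phi(\tfrac14)\ge k\big(4\log2-\tfrac54\log5\big)-\tfrac12\log\tfrac52\ge0.76\,k-0.46\ge\tfrac34(k-1).
\]
The function $\Phi$ is convex and $\Phi(1)=0$, so $\Phi(e)/(1-e)$ is nonincreasing. As $s/2<1/4$, we get $\Phi(s/2)\ge(k-1)(1-s/2)$.

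On the other hand, $-(1-s)\log(1-s)\le s-s^2/2$ and $d=(k-\beta)(1-s)/s$. Hence $-d\log(1-s)\le(k-\beta)(1-s/2)$. Altogether,
\[
\frac dq\,w\ge(\beta-1)\Big(1-\frac s2\Big)\ge(\beta-1)(1-s)=\frac dq .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{key}}
\emph{Step 1: integration by parts.} Let $\omega$ also denote the density of $d\omega$ with respect to $d\hat\mu$. Then $\omega Fr^{-1}=F^2\dot\sigma_n$ and $\omega b=F^{1-\eta}\dot E_d$, while $a=\alpha(Fr^{-1}-b)$. The tensors $\dot\sigma_j$ are divergence free and $\alpha(1+\eta)=1$, so
\[
\operatorname{div}(\omega b)=(1-\eta)\,\omega\,b\ell,\qquad\operatorname{div}(\omega a)=\omega\,(2a+b)\ell .
\]
By \eqref{evol}, the function $\Sigma=-\partial_t\log E_d(r)$ equals $b^{ij}(\nabla_i\ell_j+\ell_i\ell_j)+\tr b+O(F)$. For Lipschitz $\phi$ and smooth $f$ we therefore have
\begin{align}
\int\phi\,(\partial_tf-\Box f)\,d\omega&=-\int\big(a(\nabla\phi,\nabla f)+\phi\,b(\ell,\nabla f)\big)d\omega,\label{ibp1}\\
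\int\phi\,\Sigma\,d\omega&=\int\big(\phi\,(\tr b+\eta\,b(\ell,\ell)+O(F))-b(\ell,\nabla\phi)\big)d\omega.\label{ibp2}
\end{align}
If $f$ is only semiconvex and $\phi\ge0$, then \eqref{ibp1} holds with $\le$, because the singular part of $\nabla^2f$ is nonnegative.

The function $Z$ is semiconvex, since $\psi$ is convex, nondecreasing and Lipschitz. Also $\partial_t\,d\omega=(-\eta Q-\Sigma+O(F))\,d\omega$. Taking $\phi=e^Z$ and $f=Z$, we get for almost every $t$
\begin{equation}\label{dE}
\mathcal E'\le\int e^Z\big(\Box Z-a(\nabla Z,\nabla Z)-\tr b-\eta\,b(\ell,\ell)-\eta Q+CF\big)d\omega .
\end{equation}
Next, $Q=\partial_t\log P_0+\Sigma/d$. So Lemma \ref{lemP0}, \eqref{ibp1} and \eqref{ibp2} give
\begin{equation}\label{intQ}
\begin{aligned}
\int\phi\,Q\,d\omega={}&\int\phi\Big(\frac\beta d\tr b-D+\frac\eta d\,b(\ell,\ell)-b(\ell,\nabla\log P_0)+O(F)\Big)d\omega\\
&-\int\Big(a(\nabla\phi,\nabla\log P_0)+\frac1d\,b(\ell,\nabla\phi)\Big)d\omega .
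\end{aligned}
\end{equation}

\emph{Step 2: the zero-order terms.} Let $\alpha<1$, and put
\[
\chi=1-\psi'(w)\in[0,1],\quad\xi=\nabla Z,\quad\xi_0=q\nabla\log P_0,\quad v=-\nabla\chi,\quad\zeta=\chi\xi-v .
\]
Since $\psi''$ takes only the values $0$ and $1$, Lemmas \ref{lemP0} and \ref{lemP1} give
\[
\Box Z\le\chi\Big(\frac{n-\beta}d\tr b-qD\Big)+(1-\chi)\frac{(n-\beta)F}{r_1}-a(v,v)+CF
\]
almost everywhere. By Lemma \ref{harnack}, $-\eta Q\le-\eta\chi Q+C\FF$. We insert both inequalities in \eqref{dE}, and apply \eqref{intQ} with $\phi=\chi e^Z$, for which $\nabla\phi=e^Z\zeta$. Using $n-\beta-\eta\beta=d$, we find
\[
\mathcal E'\le C\FF\mathcal E+\int e^Z\Big((1-\chi)\Big(\frac{(n-\beta)F}{r_1}-\tr b\Big)-(q-\eta)\chi D-\mathcal J\Big)d\omega,
\]
where
\[
\mathcal J=a(\xi,\xi)+a(v,v)-\frac\eta q\,a(\zeta,\xi_0)+\eta\Big(1+\frac{\eta\chi}d\Big)b(\ell,\ell)-b\Big(\ell,\frac\eta q\chi\xi_0+\frac\eta d\zeta\Big).
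\]
Where $\chi<1$ we have $w>0$, that is, $(n-\beta)/r_1<d/E_d(r)^{1/d}$. By \eqref{trb} the first term in the integrand is nonpositive. So is the second, because $q>\eta$ and $D\ge0$.

\emph{Step 3: we show that $\mathcal J\ge c\,b(\ell,\ell)$.} Almost everywhere on $\{w\ge1\}$ we have $\chi=0$ and $\zeta=0$, so $\mathcal J\ge\eta\,b(\ell,\ell)$ there.

On $\{w<1\}$ we have $\xi_0=\xi-(1-\chi)v$. As $a$ and $b$ are diagonal, $\mathcal J$ is a sum of terms $\mathcal J_i$, one for each principal direction. Fix $i$, let $\xi,\xi_0,v,\zeta,\ell$ denote the $i$-th components, and define $y\ge0$ by $\xi^2+v^2=\eta^2y^2$. The Cauchy--Schwarz inequality gives
\[
|\chi\xi_0|\le\eta y,\qquad|\zeta|\le\sqrt{1+\chi}\,\eta y,\qquad|\zeta\xi_0|\le\tfrac32\eta^2y^2 .
\]
Let $\vartheta=1-1/\beta\in(0,1)$ and $\varsigma=s/(1-s)\in(0,1)$. Then
\[
\frac\eta q=\vartheta s,\qquad\frac\eta d=(1-\vartheta)\varsigma,\qquad\frac\beta d=\frac\varsigma\eta .
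\]
Since $1-\frac32\vartheta s>0$, Lemma \ref{overlap} yields $\mathcal J_i\ge\eta\,b^{ii}\big((1-\vartheta)I_0+\vartheta I_1\big)$, where
\begin{align*}
I_0&=\frac{\varsigma s}2y^2-\varsigma\sqrt{1+\chi}\,y|\ell|+(1+\varsigma\chi)\ell^2,\\
I_1&=\frac{\varsigma s(2-3s)}4y^2-sy|\ell|+\ell^2 .
\end{align*}
The discriminant of $I_0$ is $-\varsigma s(1-\varsigma)(1-\chi)\le0$, so $I_0\ge0$. Minimizing over $y$ gives $I_1\ge\frac{1-2s}{2-3s}\ell^2$. Since $s<1/2$, the claim follows.

\emph{Step 4: conclusion.} We have $e^Z\ge cP_1^q$ and $b^{ii}\ge b^{11}\ge F/(2r_1)$. Thus for $\alpha<1$,
\begin{equation}\label{diss}
\mathcal E'\le C\FF\mathcal E-c\int P_1^{q-1}|\nabla F|^2\,d\omega .
\end{equation}
For $\alpha=1$ we take instead $Z=q\log(FE_1(r))$, which gives the entropy of \cite{LWZZ}. Then $\eta=0$ and $q(\beta-1)=d$. In this case \eqref{diss} follows directly from \eqref{dE}, \eqref{evP}, \eqref{Dtrace} and \eqref{trb}.

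Now $r_1\ge F^{-1/\beta}$, and $E_d(r)\ge(\det r)^{d/n}\ge F^{-d/\beta}$. Since $q>1$,
\[
P_1^{q-1}\,d\omega\ge F^{(q-1)(1-\frac1\beta)-\eta-\frac d\beta}\,d\hat\mu=F^{\frac1\beta-1}\,d\hat\mu .
\]
By Lemma \ref{harnack} and Gronwall's inequality, $\mathcal E$ is bounded. Integrating \eqref{diss} proves Theorem \ref{key}.\qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec4}
\subsection{Rescaling and a criterion for convergence}
In this subsection $1\le k\le n$ and $\alpha>1/k$. We put $\tilde h=h/\rho$ and $\tau=-\log\rho$.

\begin{lem}\label{tso}
If $\rho_+\le C\rho_-$ near $T$, then $F\le C\rho^{-\beta}$.
\end{lem}

\begin{proof}
We use Tso's argument \cite{Tso}. Let $o$ be the center of an inner ball at time $t_1$. On $[0,t_1]$ we have $u_o\ge2\mu$ with $\mu=c\rho(t_1)$. At a spatial maximum of $\phi=F/(u_o-\mu)$, equations \eqref{evF} and \eqref{evu} give
\[
\partial_t\log\phi\le C\phi-\frac{\mu\tr a}{u_o-\mu}\le\phi\big(C-\beta\mu^{1+1/\beta}\phi^{1/\beta}\big).
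\]
Hence $\phi\le C\mu^{-1-\beta}$. At time $t_1$ we also have $u_o\le C\rho$, and the claim follows.
\end{proof}

\begin{prop}\label{crit}
Suppose that $c\le\tilde h\le C$ near $T$. Then $c\rho\le r_i\le C\rho$, and $\tilde h$ is bounded in $C^\infty$. If moreover $\tilde h(\cdot,\tau_j)\to1$ uniformly for some sequence $\tau_j\to\infty$, then $M_t$ contracts to a round point.
\end{prop}

\begin{proof}
\emph{Speed bounds.} Lemma \ref{tso} gives $F\le C\rho^{-\beta}$. For a lower bound we use Smoczyk's quantity \cite{Sm}, as in \cite{AMZ}. Fix $z\in M$ and $t_1$ near $T$. Let $o$ be the point at distance $\rho(t_1)$ from $X(z,t_1)$ along the outer normal. Define $t_0$ by $\rho(t_0)=N\rho(t_1)$, where $N$ is a fixed constant so large that $M_{t_0}$ encloses $o$.

The function $\phi=u_o+(1+\beta)(t-t_0)F$ is nonnegative at $t_0$. By \eqref{evF} and \eqref{evu}, it satisfies $(\partial_t-\LL)\phi\ge\phi\tr a$. So $\phi(z,t_1)\ge0$, which gives $F\ge c\rho^{-\beta}$.

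\emph{Curvature bounds.} If $k<n$, then \eqref{evP} and \eqref{Dtrace} show that $m(t)=\max F\tr r$ satisfies
\[
m'\le C\rho^{-2\beta}+C\rho^{-\beta}m .
\]
As $dt=-\rho^\beta d\rho$, we get $m\le C\rho^{1-\beta}$, and so $r_1\le C\rho$. If $k=n$, then $\tr a\ge c\rho^{-1-\beta}(r_1/\rho)^{1/(n-1)}$, and the same bound follows from \eqref{evr} by the maximum principle.

The inequality $F\ge c(r_nr_1^{k-1})^{-\alpha}$ now gives $r_n\ge c\rho$. After rescaling, \eqref{evh} is therefore uniformly parabolic and concave. The Krylov and Schauder estimates \cite{Lie} bound all derivatives of $\tilde h$.

\emph{Convergence.} Let $\varphi=|r-E_1(r)I|^2/E_1(r)^2$. By \eqref{evr},
\begin{align*}
(\partial_t-\LL)\varphi={}&-\sum_m\big(\dot\varphi^{mm}\ddot F+a^{mm}\ddot\varphi\big)(\nabla_mr,\nabla_mr)\\
&-\frac{2(\beta-1)F}{E_1(r)}\varphi+O\big(FE_1(r)\varphi\big).
\end{align*}
At an umbilic point $\dot\varphi=0$, and the sum is a positive multiple of $|\nabla(r-E_1(r)I)|^2$. This is positive definite on totally symmetric tensors $\nabla r$, because $n\ge2$. By continuity and homogeneity, the sum is nonnegative whenever $\varphi\le\varphi_0$, for some $\varphi_0>0$. At such points, and for $t$ near $T$, we get $(\partial_t-\LL)\varphi\le-c\varphi/(T-t)$.

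By assumption $\max\varphi<\varphi_0$ at time $\tau_j$ for large $j$. Hence $\varphi\le C\rho^c$ from then on, and the trace-free part of $\bar\nabla^2\tilde h$ is $O(\rho^c)$. Expanding in spherical harmonics and interpolating, we obtain
\[
\tilde h=A(\tau)+\langle B(\tau),z\rangle+O(\rho^c).
\]
So $M_t$ lies between two concentric spheres of radii $\rho(A+O(\rho^c))$, and comparison gives $A=1+O(\rho^c)$. The outer sphere, evolved until time $T$, has radius $O(\rho^{1+c})$ and encloses $x_*$. Thus $B=O(\rho^c)$. Here $c>0$ may decrease at each step.

By interpolation, $\tilde h\to1$ exponentially in $C^\infty$. The same is then true of the radial graph function divided by $\Theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Regard $F$ as a function on $\Sp^n$ as in \S\ref{proj}. Let $\bar F(t)$ be its mean value, and put $R(t)=\int_t^T\bar F$. By \eqref{evh},
\[
h(z,t)=(1+o(1))\int_t^TF(z,t')\,dt' .
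\]
So $R$ is comparable to the mean of $h$, and hence to $\rho_+$. In particular $T-t\le CR^{1+\beta}$. The Poincar\'e and H\"older inequalities and Theorem \ref{key} give
\begin{align*}
\int_t^T\|F-\bar F\|_{L^1}&\le C\Big(\int_t^T\!\!\int F^{\frac1\beta-1}|\nabla F|^2\Big)^{\frac12}\Big(\int_t^T\!\!\int F^{1-\frac1\beta}\Big)^{\frac12}\\
&\le o(1)\big(R^{1-\frac1\beta}(T-t)^{\frac1\beta}\big)^{\frac12}=o(R).
\end{align*}
Thus $h/R\to1$ in $L^1(\Sp^n)$. These support functions are uniformly Lipschitz, so the convergence is uniform. Since $\rho_-\le\Theta\le\rho_+$, we have $R/\rho\to1$. Hence $\tilde h\to1$ uniformly, and Proposition \ref{crit} applies.\qed

\subsection{Proof of Theorem \ref{thm2}}
The flow preserves the symmetry, so $x_*$ lies on the axis. We write $r_a$ and $r_b$ for the reciprocals of the axial and the rotational curvature. Let $L(t)$ be the length of $K_t$ along the axis, and let $R(t)$ be the largest distance from a point of $K_t$ to the axis. The polar angle on $\Sp^n$ is denoted by $\theta$.

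\emph{Step 1: $L\le CR$.} Write $\hat g=d\varrho^2+f(\varrho)^2g_{\Sp^{n-1}}$, and put $\mu=f'/f$ and $y=r_a/r_b$. The Codazzi and Gauss equations read
\[
(\log r_b)'=\mu(y-1),\qquad\mu'+\mu^2=-(1+\epsilon r_ar_b).
\]
The speed is $r_b^{-\beta}$ times a decreasing function of $y$, and $y=1$ at the poles. At a spatial maximum of $y$ with $y>1$ we therefore have $\mu F'=-\beta F\mu^2(y-1)\le0$ and
\[
F''\ge-\beta F\mu'(y-1)\ge\beta F(y-1).
\]
By \eqref{evol},
\[
r_b\,\partial_ty=-F''+y\mu F'+(y-1)F-\epsilon Fr_a(r_a-r_b)\le0 .
\]
Hence $r_a\le Cr_b$ on $[0,T)$. By \S\ref{proj} the same holds for the radii of $\partial K_t$. For these radii, $L=\int_0^\pi r_a\sin\theta\,d\theta$ and $r_b\sin\theta\le R$. So $L\le CR$.

\emph{Step 2: $R\le CL$.} Suppose that $L_0=L(t_0)\le\delta R_0$, where $R_0=R(t_0)$ and $\delta\le1$. Let $t_1$ be the time at which $R=R_0/2$. Then $t_1-t_0\le CR_0^{1+\beta}$.

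For $t\in[t_0,t_1]$, the part of $\partial K_t$ over the disc $\{|x'|\le R_0/4\}$ orthogonal to the axis consists of a concave and a convex graph. Their slopes are at most $4$. Their difference $\Delta(x',t)$ satisfies $\Delta(0,t)=L(t)$, and concavity gives $\Delta(x',t_0)\ge L_0(1-|x'|/R_0)$. Compare $\Delta$ with
\[
L_0\Big(\frac34-\frac{12|x'|^2}{R_0^2}\Big)-C_1\Big(\frac{L_0}{R_0^2}\Big)^\beta(t-t_0),
\]
which is smaller on the parabolic boundary. At a first touching point, both graphs would have principal curvatures at most $24L_0/R_0^2$. This would give $-\partial_t\Delta\le C(L_0/R_0^2)^\beta$, which is impossible for $C_1>C$. Hence
\[
L(t_1)\ge L_0\Big(\frac34-C\delta^{\beta-1}\Big)\ge\frac{L_0}2
\]
if $\delta$ is small.

So whenever $L/R=\delta$, this ratio stays at least $\delta/2$ until $R$ has halved, and at that time it is at least $\delta$ again. Choose $\delta$ smaller than the value of $L/R$ at some fixed time near $T$. Then $L/R\ge\delta/2$ from that time on.

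By Steps 1 and 2, $\rho_+\le C\rho_-$. Hence $L$ and $R$ are comparable to $\rho$, and $F\le C\rho^{-\beta}$ by Lemma \ref{tso}.

\emph{Step 3: $c\le\tilde h\le C$.} The body $K_t$ contains the convex hull of its two poles and its equator. It therefore suffices to show that $x_*$ has distance at least $c\rho$ from each pole. We use reflection, as in \cite{CG}.

Fix $t_0$ near $T$, and center the projection at any point $o$ of the axis enclosed by $M_{t_0}$. For $\theta\in[\frac\pi4,\frac{3\pi}4]$ we have $r_b\le C\rho$. Since $c(r_ar_b^{k-1})^{-\alpha}\le F\le C\rho^{-\beta}$, we get $r_a\ge c\rho$ there. So the plane of the equator of $K_{t_0}$ has distance at least $c_1\rho(t_0)$ from each pole, with $c_1$ independent of $o$ and $t_0$.

Now take $o$ at distance $c_1\rho(t_0)/4$ from the south pole. Let $z\mapsto z^*$ be the reflection in the hyperplane through $o$ orthogonal to the axis. The radius of the cross-sections increases from the south pole to the equator, so the part of $K_{t_0}$ south of $o$ is reflected into $K_{t_0}$. Therefore $h(z^*,t_0)\ge h(z,t_0)$ on the southern hemisphere.

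Both $h(z^*,t)$ and $h(z,t)$ solve \eqref{evh}, and they agree on the boundary of the hemisphere. By the maximum principle the inequality persists until time $T$. Hence $x_*$ does not lie south of $o$. The north pole is treated in the same way.

\emph{Step 4: a round limit.} By Proposition \ref{crit}, the translates $\tilde h(\cdot,\tau_j+\cdot)$ with $\tau_j\to\infty$ subconverge smoothly to axially symmetric, uniformly convex solutions of
\[
\partial_\tau U=U-F(\bar\nabla^2U+UI)\qquad\text{on }\Sp^n\times\R .
\]
The set of these limits is compact and invariant under time translation. Smooth solutions of an analytic parabolic equation are analytic in the space variables \cite{Fr}. So $W=\partial_\tau U$ is analytic in space, and it solves the linearized equation. We now follow an idea of Matano \cite{Ma}.

Regard $W$ as a function of $(\theta,\tau)$. Suppose that $W(0,\tau_i)$ alternates in sign for $0<\tau_1<\dots<\tau_m$. By the maximum principle, there is a path in $[0,\pi]\times[0,\tau_i]$ from $(0,\tau_i)$ to some point $(\theta_i,0)$ along which $W\ne0$. Consecutive paths are disjoint, since $W$ has opposite signs on them. This forces $\theta_1<\dots<\theta_m$. The analytic function $W(\cdot,0)$ has finitely many sign changes, so $m$ is bounded.

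It follows that $U(0,\tau)$ is eventually monotone and converges as $\tau\to\infty$. Replacing $U$ by a limit of its translates, we may assume that $W(0,\tau)=0$ for all $\tau$.

If $W\not\equiv0$, then analyticity and symmetry give $W=e(\tau)\theta^{2j}+O(\theta^{2j+2})$, with $j\ge1$ and $e\not\equiv0$. At the pole, the principal part of the linearized equation is a positive multiple of the Laplacian. The terms of order $\theta^{2j-2}$ then give $2j(2j+n-2)e=0$, a contradiction.

So $U$ is stationary, and it is the support function of a closed, strictly convex hypersurface with $E_k^\alpha=\langle X,\nu\rangle$. For $\alpha\ge1/k$ such a hypersurface is a round sphere, by \cite[Theorem 1.4]{GLM} for $k<n$ and by \cite{BCD} for $k=n$. Thus $U\equiv1$, and Proposition \ref{crit} completes the proof.\qed

\end{document}
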